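# Prescribing invariant subspace lattices and degrees of transitivity on Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite lattice with at least two elements is the invariant subspace lattice of a single operator on real or complex $\ell^2$. So is every completely distributive subspace lattice, up to isomorphism, and this determines the order types of unicellular operators. The same construction gives, for every $n$, an algebra that is $n$-transitive but not $(n+1)$-transitive. It also gives a strongly dense algebra that is not weak\* dense.

## 1. Introduction

Throughout, $\mathbb F$ is $\mathbb R$ or $\mathbb C$, Hilbert spaces are separable, and operators are bounded. $\operatorname{Lat}T$ is the lattice of closed invariant subspaces of $T$. An algebra $\mathcal A\subset B(H)$ is *$k$-transitive* if $\{(A\xi_1,\dots,A\xi_k):A\in\mathcal A\}$ is dense in $H^k$ whenever $\xi_1,\dots,\xi_k$ are linearly independent. It is strongly dense exactly when it is $k$-transitive for all $k$.

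### What was known

**How much transitivity forces density?** Lomonosov [Lom] proved that a transitive algebra on a complex space containing a nonzero compact operator is strongly dense. Kissin, Shulman and Turovskii [KST] found the real version. There the only obstruction to density is a nonscalar closable operator commuting with the algebra, so 2-transitivity suffices.

Without compact operators, a transitive algebra need not be dense. This was shown by OpenAI [OA]; see also [MT]. That algebra commutes with a nonscalar operator, so it is not 2-transitive. The question whether 2-transitivity always implies density goes back to Arveson [Ar]. Fang, Hadwin and Ravichandran [FHR] proved that it does for algebras containing a standard finite von Neumann algebra.

**Which lattices occur?** A lattice is *attainable* if it is isomorphic to $\operatorname{Lat}T$ for an operator on $\ell^2$. Determining these lattices is a classical problem [RR, Chapter 4], and the case of the two-element lattice is the invariant subspace problem. That lattice was recently attained by Claude (Anthropic) [Cl]. Badea [Ba] treated real spaces and attained the four-element Boolean lattice with a quasinilpotent operator. Direct sums with disjoint spectra give all finite Boolean lattices. I know of no other finite lattice previously attained.

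Particular infinite chains were attained by Donoghue [Don], Domar [Dom], Barría and Davidson [BD], and others. For *algebras* of operators, Halmos [Ha] realized the pentagon and Longstaff [L1] realized all completely distributive subspace lattices. For the double triangle $M_3$, the results I know are non-reflexivity theorems under extra hypotheses [L2, DWY].

### New results

All three theorems hold over both fields.

**Theorem A.** Every finite lattice with at least two elements is isomorphic to $\operatorname{Lat}T$ for a quasinilpotent operator $T$ on $\ell^2$.

In particular, there is a reflexive double triangle, and it is the lattice of one operator.

**Theorem B.**

1. Every completely distributive subspace lattice on a nonzero Hilbert space is isomorphic to $\operatorname{Lat}T$ for a quasinilpotent operator $T$ on $\ell^2$.
2. A chain is attainable if and only if it is order isomorphic to a compact subset of $\mathbb R$ with at least two points.

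**Theorem C.**

1. For every $n\ge1$ there is a weakly closed unital algebra on $\ell^2$ that is $n$-transitive but not $(n+1)$-transitive.
2. There is a proper weak\* closed unital subalgebra of $B(\ell^2)$ that is strongly dense.

### Method and credit

Three ideas come from [Cl], as presented in [Ba, MG]: a tower of nilpotent operators in which each stage is doubled, the splitting and averaging argument of Section 4, and the joining of Jordan chains by a relation $x^D=\eta y$. Everything needed from that work is proved again here.

The main new idea is to carry a *linear space* of operators $\mathcal E$ through the tower. Linear spaces can encode any finite lattice and any degree of transitivity, while matrix algebras cannot. Lemma 2 dilates any nilpotent algebra inside $\mathcal E$ to an algebra of multipliers of a larger space, which has the same structure as $\mathcal E$. Lemma 3 couples the two copies of a stage through prescribed members of $\mathcal E$, and for rank-one members it does so commutatively. Alternating the two lemmas destroys the unwanted invariant subspaces and keeps the prescribed ones.

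## 2. Pairs and extensions

A *nilpotent algebra* means a finite-dimensional algebra $\mathcal N$ of operators with $\mathcal N^d=0$ for some $d$. We write $\mathcal N^+=\mathbb FI+\mathcal N$, and $\operatorname{ball}\mathcal N$ for the closed unit ball. Put $\operatorname{alg}(t)=\operatorname{span}\{t,t^2,\dots\}$.

Operators on $K$ act coordinatewise on $K^k$. If $A$ has finite rank, then $(v,w)\mapsto\langle Av,w\rangle$ is weakly continuous on $K^k\oplus K^k$.

To *renorm* a Hilbert space is to give it an equivalent Hilbert norm. The following lemma is standard.

**Lemma 1.** Let $A_1,\dots,A_r$ belong to a nilpotent algebra on $K\oplus G$ that leaves $K$ invariant or leaves $G$ invariant. Let $A_i^K$ be the compression of $A_i$ to $K$. For each $\varepsilon>0$, we can renorm $G$ so that $\|A_i-A_i^K\oplus0\|<\varepsilon$ for all $i$.

*Proof.* The compressions $A_i^G$ generate a nilpotent algebra. Put
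$$\|g\|_\delta^2=\sum_u\delta^{-2|u|}\|ug\|^2,$$
where $u$ runs over the words in the $A_i^G$, including the empty word. Only finitely many terms are nonzero, and each $A_i^G$ has norm at most $\delta$ in this norm.

Now multiply the norm of $G$ by a small constant if $G$ is invariant, or by a large constant if $K$ is invariant. This makes the off-diagonal block small without changing the norms of the diagonal blocks. ∎

A *pair* $(K,\mathcal E)$ is a nonzero Hilbert space $K$ with a norm-closed linear space $\mathcal E\subset B(K)$ containing $I$. A *multiplier* of $\mathcal E$ is an operator $A$ with $A\mathcal E\subset\mathcal E$ and $\mathcal EA\subset\mathcal E$. The multipliers form a unital algebra contained in $\mathcal E$.

**Definition.** A pair $(K',\mathcal E')$ is an *extension* of $(K,\mathcal E)$ along an isometry $J:K\to K'$ if there are an integer $N$ and invertible operators $X,Y:K^N\to K'$ such that:

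- **(E1)** $X(v,0,\dots,0)=Y(v,0,\dots,0)=Jv$ for $v\in K$;
- **(E2)** $\mathcal E'=\{A:X^*AY\in M_N(\mathcal E)\}$;
- **(E3)** if $\mathcal E$ is an algebra, then $\mathcal E'=YM_N(\mathcal E)Y^{-1}$.

The $(1,1)$ entry in (E2) gives $J^*\mathcal E'J\subset\mathcal E$. Since $I\in\mathcal E'$, we have $X^*Y\in M_N(\mathcal E)$. Also $Y^{-1}\mathcal E'Y=(X^*Y)^{-1}M_N(\mathcal E)$. Hence, when $\mathcal E$ is an algebra, (E3) is equivalent to
$$(X^*Y)^{-1}\in M_N(\mathcal E).\tag{1}$$

Extensions compose. If $X',Y'$ describe a further extension, then $X'(X\oplus\dots\oplus X)$ and $Y'(Y\oplus\dots\oplus Y)$ describe the composite.

## 3. Two extension lemmas

**Lemma 2 (dilation).** Let $(K,\mathcal E)$ be a pair and $\mathcal N\subset\mathcal E$ a nilpotent algebra. Let $A_1,\dots,A_r\in\mathcal N$ and $\varepsilon>0$. Then there are an extension $(K\oplus G,\mathcal E')$ along $Jv=(v,0)$, a nilpotent algebra $\mathcal N'$ of *multipliers* of $\mathcal E'$, and $A_i'\in\mathcal N'$ with
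$$\|A_i'-A_i\oplus0\|<\varepsilon\qquad(1\le i\le r).$$
If $\mathcal N$ is commutative, we can arrange that $\mathcal N'=\operatorname{alg}(A_1')$.

*Proof.* **Step 1: an auxiliary algebra.** We choose:

- a finite-dimensional algebra $R=\mathbb F1\oplus\mathfrak m$, where $\mathfrak m$ is a nilpotent ideal;
- a unital homomorphism $\pi:R\to\mathcal N^+$ and elements $a_i\in\mathfrak m$ with $\pi(a_i)=A_i$;
- a linear functional $\lambda$ on $R$ with $\lambda(1)=0$ such that the form $(a,b)\mapsto\lambda(ab)$ is nondegenerate.

In general, take the usual trivial extension $R=\mathcal N^+\oplus(\mathcal N^+)^\#$, where $\#$ denotes the linear dual. Its product is
$$(c,\phi)(c',\phi')=\big(cc',\ u\mapsto\phi'(uc)+\phi(c'u)\big).$$
Put $\mathfrak m=\mathcal N\oplus(\mathcal N^+)^\#$, $a_i=(A_i,0)$, $\pi(c,\phi)=c$ and $\lambda(c,\phi)=\phi(I)$. The form is $\phi'(c)+\phi(c')$, which is nondegenerate. In this case set $R_\eta=R$ for all real $\eta$.

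In the commutative case, choose $D\ge2$ with $A_i^D=0$ for all $i$, and take
$$R=R_0=\mathbb F[x_1,\dots,x_r]/(x_1^D,\dots,x_r^D).$$
Put $a_i=x_i$, and let $\lambda$ be the coefficient of $(x_1\cdots x_r)^{D-1}$.

For $\eta\ne0$, let $R_\eta=\mathbb F[s]/(s^{D^r})$, and in it put $x_1=s$ and $x_{i+1}=x_i^D/\eta$. By base-$D$ expansion, the monomials in the $x_i$ with all exponents below $D$ form a basis. We use this basis to identify $R_\eta$ with $R$ as a vector space. Products are computed by the rules $x_i^D=\eta x_{i+1}$ for $i<r$ and $x_r^D=0$. So the product of $R_\eta$ tends to that of $R$ as $\eta\to0$. For $\eta\neq0$, the space $\mathfrak m$ is spanned by the positive powers of $a_1$ in $R_\eta$.

**Step 2: the representation.** Fix a basis $e_1=1,e_2,\dots,e_N$ of $R$, so that $R\otimes K=K^N$. Let $\rho_\eta(a)$ be left multiplication by $a$ in $R_\eta$, tensored with $I_K$. For real $\delta$, define $Q_\delta:R\otimes K\to K$ by
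$$Q_\delta(a\otimes v)=\pi(a)v+\delta\lambda(a)v.$$
Since $Q_0\rho_0(a)=\pi(a)Q_0$, the space $G=\ker Q_0$ is invariant under $\rho_0$. Define
$$U_\delta:R\otimes K\to K\oplus G,\qquad U_\delta f=(Q_\delta f,\ f-1\otimes Q_0f).$$
Then $U_\delta(1\otimes v)=Jv$ and $J^*U_\delta=Q_\delta$, and $U_0$ is invertible.

The operator $U_0\rho_0(a)U_0^{-1}$ leaves $G$ invariant and has compression $\pi(a)$ to $K$. By Lemma 1 we can renorm $G$ so that
$$\|U_\delta\rho_\eta(a_i)U_\delta^{-1}-A_i\oplus0\|<\varepsilon\tag{2}$$
holds at $\delta=\eta=0$. By continuity, $U_\delta$ is invertible and (2) holds for all sufficiently small $\delta$ and $\eta$.

Consider the matrix
$$\Theta_{\delta,\eta}=\big[\pi(e_ie_j)+\delta\lambda(e_ie_j)I\big]_{i,j}\in M_N(\mathcal N^+),$$
with the products $e_ie_j$ taken in $R_\eta$. We have $\Theta_{\delta,0}=\Theta_{0,0}+\delta\Lambda$, where $\Lambda$ is an invertible scalar matrix. The algebra $M_N(\mathcal N^+)$ is finite-dimensional, so $\Theta_{\delta,0}$ is invertible in it for all but finitely many $\delta$. Fix a small such $\delta$. Then fix $\eta\ne0$ so small that (2) holds and $\Theta_{\delta,\eta}$ is invertible in $M_N(\mathcal N^+)$.

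**Step 3: the extension.** Put $\sigma(a)=U_\delta\rho_\eta(a)U_\delta^{-1}$, $\mathcal N'=\sigma(\mathfrak m)$ and $A_i'=\sigma(a_i)$. Define
$$\mathcal E'=\{A:\ J^*\sigma(a)A\sigma(b)J\in\mathcal E\text{ for all }a,b\in R\}.$$
Each $\sigma(a)$ is a multiplier of $\mathcal E'$. Conditions (E1) and (E2) hold with
$$Y(v_j)=\sum_j\sigma(e_j)Jv_j,\qquad X(v_j)=\sum_j\sigma(e_j)^*Jv_j.$$
Here $Y=U_\delta$ and $X^*Y=\Theta_{\delta,\eta}$, so $X$ and $Y$ are invertible. Both $\Theta_{\delta,\eta}$ and its inverse lie in $M_N(\mathcal N^+)\subset M_N(\mathcal E)$. This gives $I\in\mathcal E'$ and (1). ∎

In a space $K\oplus K\oplus G$, we write $\iota_-$ and $\iota_+$ for the inclusions of the first and second summands.

**Lemma 3 (coupling).** Let $(K,\mathcal E)$ be a pair and $\mathcal N$ a nilpotent algebra of multipliers of $\mathcal E$. Let $\mathcal F\subset\mathcal E$ be a finite set of finite-rank operators, and let $\varepsilon>0$. Then there are an extension $(K',\mathcal E')$ along $J=(\iota_-+\iota_+)/\sqrt2$, where $K'=K\oplus K\oplus G$, and a nilpotent algebra $\mathcal N'\subset\mathcal E'$ such that:

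- **(a)** $\operatorname{dist}(A_-\oplus A_+\oplus0,\mathcal N')<\varepsilon$ for all $A_\pm\in\operatorname{ball}\mathcal N$;
- **(b)** for all $k\ge1$, $B\in\mathcal F$ and $v\in(K')^k$, some finite-rank $A\in\mathcal N'$ satisfies $Av=\iota_+B\iota_-^*v$.

If $\mathcal N=\operatorname{alg}(t)$ and the members of $\mathcal F$ have rank one, we can instead make $\mathcal N'$ commutative, with (b) asserted only for $k=1$.

*Proof.* For the first assertion, take $G=0$ and $\mathcal E'=M_2(\mathcal E)$. Let $X=Y$ be a scalar orthogonal matrix with first column $(1,1)/\sqrt2$, and put
$$\mathcal N'=\begin{pmatrix}\mathcal N&0\\ \operatorname{span}(\mathcal N^+\mathcal F\mathcal N^+)&\mathcal N\end{pmatrix}.$$
This algebra contains $A_-\oplus A_+$ and $\iota_+B\iota_-^*$ themselves.

We turn to the commutative assertion. Let $t^d=0$, $D=2d$, and $R=\mathbb F[x,y]/(x^D,y^D)$. As a topological vector space, let
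$$K'=(R\otimes K)\oplus(R\otimes K)=K^N,\qquad N=2D^2.$$
We use the monomial basis of $R$, beginning with $1$. Put $\mathcal E'=M_N(\mathcal E)$ in these coordinates. Let $\mathcal N'$ consist of the operators
$$\begin{pmatrix}a\otimes I&0\\ F&a\otimes I\end{pmatrix},\qquad a\in xR+yR,\quad F\in R\otimes\operatorname{span}(\mathcal N^+\mathcal F\mathcal N^+),$$
where $R$ acts on itself by multiplication. This is a commutative nilpotent algebra contained in $\mathcal E'$. We write $x,y$ also for its members with $F=0$ and $a=x,y$.

**The inner product and (a).** Write $f=\sum x^iy^j\otimes f_{ij}$ for $f\in R\otimes K$. Define
$$\iota_-v=(1\otimes v,0),\qquad \pi_-(f,g)=\sum_{i<d}t^if_{i0},$$
$$\iota_+v=\Big(0,\sum_{j<d}x^{D-1}y^{D-1-j}\otimes t^jv\Big),\qquad \pi_+(f,g)=g_{D-1,D-1}.$$
Then $\pi_\pm\iota_\pm=I$, $\pi_\mp\iota_\pm=0$, and
$$\pi_-x=t\pi_-,\qquad\pi_-y=0,\qquad x\iota_+=0,\qquad y\iota_+=\iota_+t.$$

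The first copy of $R\otimes K$ splits as $\iota_-K\oplus G_-$, where $G_-$ is the kernel of $\pi_-$ in that copy. The space $G_-$ is invariant under $x$ and $y$. The second copy splits likewise as $\iota_+K\oplus G_+$, and there $\iota_+K$ is invariant.

Declare these four summands orthogonal and $\iota_\pm$ isometric, and put $G=G_-\oplus G_+$. Then $\iota_\pm^*=\pi_\pm$. Applying Lemma 1 in each copy, renorm $G_\pm$ so that $x$ and $y$ are as close as we wish to $t\oplus0\oplus0$ and $0\oplus t\oplus0$. Since $\mathcal N$ is spanned by finitely many positive powers of $t$, this gives (a).

**The extension property.** In the original coordinates, $J$ is a column and $J^*=(\pi_-+\pi_+)/\sqrt2$ is a row. Both have entries in $\mathcal N^+$ and first entry $I/\sqrt2$.

Let $Y:K^N\to K'$ be the identity matrix with its first column replaced by $J$. Let $X^*:K'\to K^N$ be the identity matrix with its first row replaced by $J^*$. Both matrices are invertible in $M_N(\mathcal N^+)$, which consists of multipliers of $M_N(\mathcal E)$. So (E1)–(E3) hold.

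**Proof of (b).** Let $B=\langle\cdot,\alpha\rangle\beta$ and $v=(f,g)$. We may assume $B\pi_-v\ne0$. Then $\langle t^if_{i0},\alpha\rangle\ne0$ for some $i<d$. Hence
$$h=\sum_{p,q}\langle t^if_{pq},\alpha\rangle\,x^py^q\in R$$
has a nonzero term of degree less than $d$.

We claim that $m_j=x^{D-1}y^{D-1-j}$ lies in $Rh$ for every $j<d$. Let $\lambda$ be the coefficient of $x^{D-1}y^{D-1}$, so that the form $\lambda(ab)$ is nondegenerate. If the claim fails, some $u\in R$ satisfies $\lambda(uRh)=0$ and $\lambda(um_j)\ne0$. Thus $uh=0$, and the coefficient of $y^j$ in $u$ is nonzero. The lowest homogeneous parts of $u$ and $h$ both have degree less than $d$. Their product is a nonzero polynomial of degree less than $D$, so it is nonzero in the graded algebra $R$. This contradicts $uh=0$.

Choose $b_j\in R$ with $b_jh=m_j$. Let $A\in\mathcal N'$ have $a=0$ and $F=\sum_{j<d}b_j\otimes t^jBt^i$. Then $A$ has finite rank, and
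$$Av=\Big(0,\sum_{j<d}m_j\otimes t^j\beta\Big)=\iota_+\beta.$$
Multiplying $A$ by $\langle\pi_-v,\alpha\rangle$ proves (b). ∎

## 4. The limit algebra

We construct pairs $(K_n,\mathcal E_n)$ in one of two modes.

- In the *general mode*, $\mathcal R_n$ is the set of finite-rank operators in $\mathcal E_n$, and every $k\ge1$ is *admissible*.
- In the *single-operator mode*, $\mathcal R_n$ is the set of rank-one operators in $\mathcal E_n$, and only $k=1$ is admissible.

In either mode, put
$$Z_n^k=\{(v,w)\in K_n^k\oplus K_n^k:\ \langle Bv,w\rangle=0\text{ for all }B\in\mathcal R_n\}.$$

**Proposition 4.** Fix a pair $(K_0,\mathcal E_0)$ and a mode. There are successive extensions $(K_n,\mathcal E_n)$, with $K_0\subset K_1\subset\cdots$, and a norm-closed algebra $\mathcal A$ on the infinite-dimensional completion $H$ of $\bigcup K_n$, with the following properties. Here $P_n$ is the projection onto $K_n$.

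1. $P_nA|_{K_n}\in\mathcal E_n$ for all $n$ and all $A\in\mathbb FI+\mathcal A$.
2. If $k$ is admissible, $\xi,\zeta\in H^k$, and $\langle A\xi,\zeta\rangle=0$ for all $A\in\mathcal A$, then $\operatorname{dist}((\xi,\zeta),Z_n^k)\to0$.
3. In the single-operator mode, $\mathcal A$ is the norm closure of $\operatorname{alg}(T)$ for a quasinilpotent operator $T$.

*Proof.* **Tests.** As soon as $K_j$ has been constructed, fix a dense sequence in it. Let $\Gamma_n\subset K_n$ consist of the first $n$ terms of each of the sequences for $K_0,\dots,K_n$.

A *test at stage $n$* is a triple $(k,p,r)$ where $k\le n$ is admissible, $p\in\Gamma_n^{2k}$, $r\in\{1,\frac12,\dots,\frac1n\}$, and
$$\operatorname{dist}(p,Z_n^k)>2r.$$
There are finitely many tests at each stage.

**The inductive step.** We also construct nilpotent algebras $\mathcal N_n$ of multipliers of $\mathcal E_n$. In the single-operator mode, $\mathcal N_n=\operatorname{alg}(t_n)$. Start with $\mathcal N_0=0$ and $t_0=0$.

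Given stage $n$ and any $\varepsilon_n>0$, we construct stage $n+1$ on $K_{n+1}=K_n\oplus K_n\oplus G_n$, with $K_n$ embedded by $v\mapsto(v,v,0)/\sqrt2$. We also obtain $\mu_n>0$, and the following conditions hold.

- **(S)** For $A_\pm\in\operatorname{ball}\mathcal N_n$, the operator $A_-\oplus A_+\oplus0$ is within $\varepsilon_n$ of $\operatorname{ball}\mathcal N_{n+1}$.
- **(T)** If $(k,p,r)$ is a test at stage $n$ and $(v,w)\in K_{n+1}^{2k}$ is within $r$ of $p$, then $\operatorname{Re}\langle Av,w\rangle\ge\mu_n$ for some $A\in\operatorname{ball}\mathcal N_{n+1}$.
- **(C)** In the single-operator mode, $\|t_{n+1}-t_n\oplus t_n\oplus0\|\le\varepsilon_n$.

For each test, the closed ball of radius $2r$ about $p$ in $K_n^{2k}$ is weakly compact. It is covered by the weakly open sets $\{\langle Bv,w\rangle\ne0\}$ with $B\in\mathcal R_n$. Choose a finite set $\mathcal F\subset\mathcal R_n$ that gives a subcover for every test. Apply Lemma 3 with a small error, using its commutative form in the single-operator mode. We obtain $K'$, $\mathcal E'$ and $\mathcal N'$.

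Suppose $(v,w)\in(K')^{2k}$ is within $r$ of $p$. Then $(\sqrt2\iota_-^*v,\sqrt2\iota_+^*w)$ is within $\sqrt2r$ of $p$ in $K_n^{2k}$. So $\langle\iota_+B\iota_-^*v,w\rangle\ne0$ for some $B\in\mathcal F$. By Lemma 3(b) and scaling, $\operatorname{Re}\langle Av,w\rangle>2$ for some finite-rank $A\in\mathcal N'$. By weak compactness again, one finite set $\mathcal T\subset\mathcal N'$ supplies such an $A$ for all tests and all these $(v,w)$.

Now apply Lemma 2 to a list containing $\mathcal T$ and a basis of $\mathcal N'$. In the single-operator mode, begin the list with an element close to $t_n\oplus t_n\oplus0$, supplied by Lemma 3(a), and let $t_{n+1}$ be its approximant. This defines stage $n+1$.

If the errors in the two lemmas are small enough, then (C) holds. So does (S), because rescaling an approximant of a contraction into the unit ball at most doubles the error.

For (T), note that projection onto $K'$ does not increase the distance to $p$. If the error in Lemma 2 is small enough, the approximant $A'$ of some member of $\mathcal T$ therefore satisfies $\operatorname{Re}\langle A'v,w\rangle>1$. Normalizing these finitely many approximants gives $\mu_n$. If there are no tests, take $\mu_n=1$.

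**Choice of errors.** Put $\varepsilon_0=1$. For $n\ge1$, both $\mathcal N_n$ and $\mu_{n-1}$ are known before $\varepsilon_n$ is chosen. We require
$$\varepsilon_n\le\varepsilon_{n-1}/2,\qquad\varepsilon_n\le\mu_{n-1}/n.\tag{3}$$

In the single-operator mode, let $d_n$ be the nilpotency index of $t_n$. On the space of polynomials $q$ with $q(0)=0$ and $\deg q<d_n$, the function $\|q(t_n)\|$ is a norm. We can therefore take $\varepsilon_n$ so small that any operators $U,V$ with $\|V\|\le\|t_n\|$ and $\|U-V\|\le2\varepsilon_n$ satisfy
$$\|U^{d_n}-V^{d_n}\|\le n^{-d_n},\qquad\|q(U)-q(V)\|\le\|q(t_n)\|/n\tag{4}$$
for all these $q$.

**The algebra, and assertions 1 and 3.** For $A\in B(K_n)$, the operator $A\oplus A\oplus0$ on $K_{n+1}$ extends $A$. Iterating gives an extension $\widehat A\in B(H)$, and $A\mapsto\widehat A$ is an isometric homomorphism. Define
$$\mathcal A=\{A\in B(H):\operatorname{dist}(A,\widehat{\mathcal N}_n)\to0\}.$$
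This is a norm-closed algebra. For $m\ge n$, the compression of $\mathcal N_m\subset\mathcal E_m$ to $K_n$ lies in $\mathcal E_n$. Passing to the limit proves assertion 1.

In the single-operator mode, (C) shows that $T=\lim\widehat t_n$ exists and belongs to $\mathcal A$, with $\|T-\widehat t_n\|\le2\varepsilon_n$. By (4), $\|T^{d_n}\|^{1/d_n}\le1/n$, so $T$ is quasinilpotent. Every $A\in\mathcal A$ is a limit of operators $q_n(\widehat t_n)$ with $q_n(0)=0$ and $\deg q_n<d_n$. By (4), also $q_n(T)\to A$. This proves assertion 3.

**Splitting.** Let $m>n$ and $\nu=2^{m-n-1}$. Composing the maps $\iota_\pm$ gives $\nu$ isometries $\iota_s:K_{n+1}\to K_m$ with orthogonal ranges. The inclusion of $K_{n+1}$ in $K_m$ is $\nu^{-1/2}\sum_s\iota_s$.

Given any $A_s\in\operatorname{ball}\mathcal N_{n+1}$, put $S=\sum_s\iota_sA_s\iota_s^*$. The norm of a direct sum is the maximum of the norms. So (S) and induction on $m$ show that $S$ is within $\varepsilon_{n+1}+\dots+\varepsilon_{m-1}$ of $\operatorname{ball}\mathcal N_m$. Continuing to apply (S) with $A_-=A_+$ gives a Cauchy sequence with limit in $\mathcal A$. Hence
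$$\|\widehat S\|\le1,\qquad\operatorname{dist}(\widehat S,\mathcal A)\le\sum_{j>n}\varepsilon_j\le2\varepsilon_{n+1}.\tag{5}$$

**Assertion 2.** Suppose it fails for $z=(\xi,\zeta)$. Then there is $r>0$, with $1/r$ an integer, such that $\operatorname{dist}(z,Z_n^k)>3r$ for infinitely many $n$. Choose $p\in\bigcup_n\Gamma_n^{2k}$ with $\|p-z\|\le r/2$. Then $(k,p,r)$ is a test at infinitely many stages $n$. Fix one of these, and let $m>n$.

Put $(v_s,w_s)=\sqrt\nu\,\iota_s^*P_mz$. Since $\sqrt\nu\,\iota_s^*p=p$, we have
$$\frac1\nu\sum_s\|(v_s,w_s)-p\|^2\le\|P_mz-p\|^2\le r^2/4.$$
So $(v_s,w_s)$ is within $r$ of $p$ for at least three quarters of the indices $s$. For these indices choose $A_s$ by (T), and for the others put $A_s=0$. Then
$$\operatorname{Re}\langle\widehat SP_m\xi,P_m\zeta\rangle=\frac1\nu\sum_s\operatorname{Re}\langle A_sv_s,w_s\rangle\ge\tfrac34\mu_n.$$

On the other hand, (5) and the hypothesis give $|\langle\widehat S\xi,\zeta\rangle|\le2\varepsilon_{n+1}\|\xi\|\|\zeta\|$. Let $m\to\infty$, using $\|\widehat S\|\le1$. With (3), we obtain
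$$\tfrac34\mu_n\le\frac{2\mu_n}{n+1}\|\xi\|\|\zeta\|.$$
This is false for large $n$. ∎

## 5. Proofs of the theorems

Composing the extensions in Proposition 4 gives invertible maps $X_n,Y_n:K_0^{N_n}\to K_n$ with
$$\mathcal E_n=\{B:X_n^*BY_n\in M_{N_n}(\mathcal E_0)\}.\tag{6}$$
By (E1), $X_{n+1}$ and $Y_{n+1}$ restrict to $X_n$ and $Y_n$ on the first $N_n$ coordinates. The map $B\mapsto X_n^*BY_n$ preserves rank, and
$$\langle Bv,w\rangle=\langle(X_n^*BY_n)Y_n^{-1}v,\ X_n^{-1}w\rangle.\tag{7}$$

For Theorems A and B we use the single-operator mode. In each case we specify closed subspaces $V(c),W(c)\subset K_0$, indexed by the lattice, with $\mathcal E_0V(c)\perp W(c)$. Put
$$V_n(c)=Y_n\big(V(c)^{N_n}\big),\qquad W_n(c)=X_n\big(W(c)^{N_n}\big).$$
These subspaces increase with $n$. Let $V_\infty(c)$ and $W_\infty(c)$ be the closures of their unions. By (6) and Proposition 4(1),
$$T^jV_\infty(c)\perp W_\infty(c)\qquad(j\ge0).\tag{8}$$

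### Proof of Theorem A

Let $L$ be the lattice. Give $K_0$ an orthonormal basis $e_{a,b}$ indexed by the pairs $a,b\in L$ with $a\not\le b$. Let $\mathcal E_0$ be spanned by the matrix units $e_{a,b}\mapsto e_{a',b'}$ for which $a\not\le b'$. It contains $I$. Put
$$V(c)=\operatorname{span}\{e_{a,b}:a\le c\},\qquad W(c)=\operatorname{span}\{e_{a,b}:c\le b\}.$$
Then $\mathcal E_0V(c)\perp W(c)$. Moreover,
$$V(c)\perp W(c')\iff c\le c',\tag{9}$$
since $e_{c,c'}$ lies in both spaces when $c\not\le c'$.

Let $(v,w)\in Z_n^1$. Apply (7) to the matrix units of $M_{N_n}(\mathcal E_0)$. We find that $a\le b'$ whenever $e_{a,b}$ occurs in a coordinate of $Y_n^{-1}v$ and $e_{a',b'}$ occurs in a coordinate of $X_n^{-1}w$. If $c$ is the join of the elements $a$ that occur in $Y_n^{-1}v$, then $v\in V_n(c)$ and $w\in W_n(c)$. Thus every $Z_n^1$ is contained in
$$Z=\bigcup_{c\in L}V_\infty(c)\times W_\infty(c),$$
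which is closed because $L$ is finite.

Let $M\in\operatorname{Lat}T$. By Proposition 4(2), $M\times M^\perp\subset Z$. A vector space over $\mathbb F$ is not a finite union of proper subspaces. So for a single $c$ we have $M\subset V_\infty(c)$ and $M^\perp\subset W_\infty(c)$. These two spaces are orthogonal by (8), and therefore
$$M=V_\infty(c),\qquad M^\perp=W_\infty(c).$$

Conversely, fix $c$, and let $M$ be the invariant subspace generated by $V_\infty(c)$. By (8), $M\perp W_\infty(c)$. By the preceding paragraph, $M=V_\infty(c')$ and $M^\perp=W_\infty(c')$ for some $c'$. Hence $V(c)\perp W(c')$ and $V(c')\perp W(c)$, and (9) gives $c=c'$. So $V_\infty(c)$ is invariant.

Finally, $c\le c'$ implies $V_\infty(c)\subset V_\infty(c')$. Conversely, this inclusion gives $V(c)\perp W(c')$, so $c\le c'$. Thus $c\mapsto V_\infty(c)$ is an order isomorphism of $L$ onto $\operatorname{Lat}T$. ∎

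### Proof of Theorem B

**Part 1.** Let $L$ be a completely distributive subspace lattice on $K_0$. As usual, a subspace lattice contains $0$ and $K_0$ and is closed under arbitrary intersections and closed spans. For $b\in L$, put $b_-=\bigvee\{e\in L:b\not\subset e\}$. We use the characterization in [L1]: $L$ is completely distributive if and only if
$$c=\bigcap\{b_-:b\in L,\ b\not\subset c\}\qquad\text{for every }c\in L.\tag{10}$$

Let $\mathcal E_0$ be the algebra of all operators leaving every member of $L$ invariant. It contains $\langle\cdot,\alpha\rangle\beta$ whenever $\beta\in b$ and $\alpha\perp b_-$.

For $u\in K_0$, put $c(u)=\bigvee\{b\in L:u\notin b_-\}$. The rank-one operators just described show that $c(u)\subset\overline{\operatorname{span}}\,\mathcal R_0u$. If $b\not\subset c(u)$, then $u\in b_-$, so (10) gives $u\in c(u)$. Thus
$$u\in c(u)\subset\overline{\operatorname{span}}\,\mathcal R_0u.\tag{11}$$

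Take $V(c)=c$ and $W(c)=c^\perp$. Since $\mathcal E_0$ is an algebra, (1) shows that $X_n^*Y_n$ maps $c^{N_n}$ onto itself. Hence $K_n$ is the orthogonal sum of $V_n(c)$ and $W_n(c)$. It follows that
$$V_\infty(c)^\perp=W_\infty(c),\qquad P_nV_\infty(c)=V_n(c).$$
By (8), each $V_\infty(c)$ is invariant. Since $P_0V_\infty(c)=c$, the map $c\mapsto V_\infty(c)$ is an order embedding of $L$ in $\operatorname{Lat}T$.

It remains to prove surjectivity. By (E3), $\mathcal E_n$ consists of all operators leaving every $V_n(c)$ invariant. So $B\in\mathcal R_m$ implies $BP_m|_{K_n}\in\mathcal R_n$ for all $n\ge m$.

Let $M\in\operatorname{Lat}T$, $\xi\in M$ and $\zeta\perp M$. Proposition 4(2) gives $\langle BP_m\xi,\zeta\rangle=0$ for all $B\in\mathcal R_m$. Thus $\mathcal R_mP_m\xi\subset M$.

Write $Y_m^{-1}P_m\xi=(u_j)$ and put $c=\bigvee_jc(u_j)$. The set $Y_m^{-1}\mathcal R_mY_m$ contains every matrix with one entry in $\mathcal R_0$ and all other entries zero. By (11),
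$$P_m\xi\in V_m(c)\subset M.$$
Taking the join of these $c$ over all $\xi\in M$, we obtain $c_m\in L$ with $P_mM\subset V_m(c_m)\subset M$. Applying $P_0$ shows that $c_m=P_0M$, independently of $m$. Hence $M=V_\infty(P_0M)$.

**Part 2.** Suppose $\operatorname{Lat}T$ is a chain, and let $(e_i)$ be an orthonormal basis. The function $M\mapsto\sum2^{-i}\|P_Me_i\|^2$ is bounded, strictly increasing, and continuous along monotone sequences. Every real sequence has a monotone subsequence, so the range of this function on $\operatorname{Lat}T$ is compact.

Conversely, let $C\subset[0,1]$ be compact and contain $0$ and $1$. Then $\{L^2(0,s):s\in C\}$ is a subspace lattice on $L^2(0,1)$. It is a complete chain, hence completely distributive, and Part 1 applies. ∎

### Proof of Theorem C

We use the usual description of $k$-transitivity by annihilators of small rank; see [Az].

Let $m\in\{2,3,\dots,\infty\}$, and let $K_0$ have dimension $m$ and orthonormal basis $(e_i)$. Choose nonzero real numbers $\delta_i$ with $\sum|\delta_i|<\infty$ and $\sum\delta_i=0$. Put
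$$\Delta=\operatorname{diag}(\delta_i),\qquad\mathcal E_0=\{B:\operatorname{tr}(\Delta B)=0\}.$$
Then $I\in\mathcal E_0$. Apply Proposition 4 in the general mode.

For $k$-tuples $v,w$, write $v\otimes w=\sum_i\langle\cdot,w_i\rangle v_i$. Let $k<m$ and $(v,w)\in Z_n^k$. By (6) and (7), the operator $F=(Y_n^{-1}v)\otimes(X_n^{-1}w)$ annihilates all finite-rank members of $M_{N_n}(\mathcal E_0)$ under the trace pairing.

Consequently, on the finite-rank operators on $K_0$, each functional $\operatorname{tr}(F_{ij}\,\cdot)$ vanishes on the kernel of $\operatorname{tr}(\Delta\,\cdot)$. So each entry $F_{ij}$ is a scalar multiple of $\Delta$. But $\operatorname{rank}F_{ij}\le k<\operatorname{rank}\Delta$. Thus $F=0$, and hence $v\otimes w=0$.

Now suppose $\xi,\zeta\in H^k$ and $\langle A\xi,\zeta\rangle=0$ for all $A\in\mathcal A$. Proposition 4(2) and continuity give $\xi\otimes\zeta=0$. If the $\xi_i$ are linearly independent, this forces $\zeta=0$. Therefore $\mathcal A$ is $k$-transitive for every $k<m$.

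On the other hand, Proposition 4(1) gives
$$\sum_i\delta_i\langle Ae_i,e_i\rangle=0\qquad(A\in\mathbb FI+\mathcal A).\tag{12}$$

If $m$ is finite, (12) passes to the weak operator closure of $\mathbb FI+\mathcal A$. That algebra is $(m-1)$-transitive, and (12) shows that it is not $m$-transitive. This proves Part 1.

If $m=\infty$, then $\mathcal A$ is strongly dense. The functional in (12) is nonzero and weak\* continuous, so the weak\* closure of $\mathbb FI+\mathcal A$ is a proper subalgebra. This proves Part 2. ∎

## References

- [Ar] W. Arveson, *A density theorem for operator algebras*, Duke Math. J. 34 (1967), 635–647.
- [Az] E. Azoff, *On finite rank operators and preannihilators*, Mem. Amer. Math. Soc. 357 (1986).
- [Ba] C. Badea, *Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces*, arXiv:2612.11974.
- [BD] J. Barría and K. R. Davidson, *Unicellular operators*, Trans. Amer. Math. Soc. 284 (1984), 229–246.
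- [Cl] Claude (Anthropic), preprint constructing a Hilbert space operator without nontrivial invariant subspaces, December 2026. Cited through [Ba] and [MG].
- [Dom] Y. Domar, *Translation invariant subspaces of weighted $l^p$ and $L^p$ spaces*, Math. Scand. 49 (1981), 133–144.
- [Don] W. F. Donoghue, *The lattice of invariant subspaces of a completely continuous quasi-nilpotent transformation*, Pacific J. Math. 7 (1957), 1031–1035.
- [DWY] A. Dong, W. Wu and W. Yuan, *On small subspace lattices in Hilbert space*, J. Aust. Math. Soc., doi:10.1017/S1446788713000384.
- [FHR] J. Fang, D. Hadwin and M. Ravichandran, *On transitive algebras containing a standard finite von Neumann subalgebra*, arXiv:math/0611290.
- [Ha] P. R. Halmos, *Reflexive lattices of subspaces*, J. London Math. Soc. (2) 4 (1971), 257–263.
- [KST] E. Kissin, V. S. Shulman and Yu. V. Turovskii, *On transitive operator algebras in real Banach spaces*, arXiv:2210.10471.
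- [L1] W. E. Longstaff, *Strongly reflexive lattices*, J. London Math. Soc. (2) 11 (1975), 491–498.
- [L2] W. E. Longstaff, *Non-reflexive double triangles*, J. Austral. Math. Soc. Ser. A 35 (1983), 349–356.
- [Lom] V. I. Lomonosov, *Invariant subspaces for the family of operators which commute with a completely continuous operator*, Funct. Anal. Appl. 7 (1973), 213–214.
- [MG] D. Mathur and D. Gupta, *Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces*, arXiv:2612.12033.
- [MT] V. Müller and Yu. Tomilov, *On the AI's solution to the hyperinvariant subspace problem*, arXiv:2612.00340.
- [OA] OpenAI, *Backward intertwiners and a transitive commutant*, preprint, September 2026, github.com/openai/math.
- [RR] H. Radjavi and P. Rosenthal, *Invariant Subspaces*, Springer, 1973.
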